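\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\ee{\mathbf E}
\def\pp{\mathbf P}
\def\LL{\mathcal L}
\def\ZZ{\mathcal Z}
\def\uu{\mathbf u}
\def\e{\epsilon}
\def\f{\varphi}
\def\err{\operatorname{err}}

\title{Internal DLA with Drift and the Heat Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Release particles one at a time from the origin of $\Z^2$. Each steps North or East, with probability $1/2$ each, until it finds a vacant site, and there it stays. The first particle stays at the origin. The set $A(T)$ occupied by the first $T$ particles is the simplest cluster of internal Diffusion-Limited Aggregation (internal DLA) with a drift. This example was proposed by James Propp. The cluster has length of order $T^{2/3}$ and width of order $T^{1/3}$, and its continuum limit is a set known as the heat ball.

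In this paper we determine the geometry of the heat ball and the size of the fluctuations around it. We prove that the heat ball is strictly convex in every dimension, and that its boundary is smooth except at exactly two points. Using convexity, we then prove that the largest fluctuation along the sides of $A(T)$ is of exact order $\sqrt{\log T}$. The front of the cluster behaves quite differently. The length of $A(T)$ fluctuates on the scale $T^{1/6}$ and obeys a central limit theorem.

Meakin and Deutch \cite{MD} introduced internal DLA in order to find out how smooth a surface grown by diffusion can be. For walks without drift the answer is well developed. Lawler, Bramson and Griffeath \cite{LBG} showed that the limit shape is a ball. Asselah and Gaudilli\`ere \cite{AG} and Jerison, Levine and Sheffield \cite{JLS,JLS2} bounded the largest fluctuation by $O(\log T)$ in the plane and by $O(\sqrt{\log T})$ in higher dimensions, and the second bound is sharp \cite{AG3}. The averaged fluctuations are gaussian \cite{JLS3,JLS4}, also for extended sources \cite{Dar} and on general cylinders \cite{BSY}. Levine and Peres \cite{LP} identified the limit shape for general sources by means of an obstacle problem.

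With a drift, the obstacle problem becomes parabolic. Lucas \cite{Luc} constructed the heat ball, showed that it is bounded, and proved a shape theorem for a family of drifted walks. In the last section of \cite{JLS4}, Jerison, Levine and Sheffield ask whether its boundary is regular and whether it is convex. They suggest approaching convexity through the ratio $u/h$ of the odometer function to the heat kernel, which appears numerically to be log concave. We answer both questions by proving that this ratio is log concave after a projective change of variables. We know of no earlier answer to either question, and of no earlier sharp estimate of the fluctuations in the presence of a drift.

A word on terminology is in order. In textbooks, a heat ball is a superlevel set of the heat kernel, and the mean value formula on it carries a singular weight. On the set studied here, which Lucas calls the true heat ball, the mean value formula holds with constant weight. This set is defined by a free boundary problem, and no formula for it is known.

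The theorems are stated in Section \ref{results}, and Section \ref{heuristic} explains informally where the two sizes of fluctuation come from. Section \ref{geometry} treats the heat ball. In Section \ref{obstacle} we compare the lattice and continuum obstacle problems. Sections \ref{sides} and \ref{front} prove the two fluctuation theorems, and the last section lists what remains open.

\section{Main results for the drifted walk}\label{results}

For $(x,t)\in\R^d\times\R$, let $h(x,t)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ if $t>0$, and $h=0$ otherwise. The \emph{heat ball} is the unique open set $H\subset\R^d\times(0,\infty)$ such that
\begin{equation}\label{udef}
u:=h-h*1_H\ge0,\qquad H=\{u>0\},
\end{equation}
where $*$ is convolution in space and time. Thus the odometer function $u$ solves
\[
u_t-\tfrac12\Delta u=-1_{\{u>0\}},\qquad u(\cdot,0)=\delta_0 .
\]
The factor $1/2$ suits the random walk, and changes the set in \cite{JLS4} only by a linear map.

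\begin{theorem}\label{convex} (Shape of the heat ball) Let $d\ge1$.
\begin{enumerate}[(a)]
\item The function $t\log(u/h)$ is concave in $(x,t)$, and the sets $\{u/h>c\}$, $c\ge0$, are convex. In particular $H$ is convex. It has the form
\[
H=\{(x,t):0<t<\tau,\ |x|<R(t)\},\qquad \tau<\infty .
\]
\item $R\in C^\infty(0,\tau)$ and $R''<0$.
\item As $s\downarrow0$,
\[
\frac{R(s)^2}{s\log(1/s)}\to d+2,\qquad
\frac{R(\tau-s)^2}{s}\to\infty,\qquad
\liminf\frac{R(\tau-s)^2}{s\log\log(1/s)}\le2 .
\]
\end{enumerate}
Consequently $\partial H$ is a $C^1$ hypersurface. Away from the poles $(0,0)$ and $(0,\tau)$ it is $C^\infty$, with positive Gauss curvature. At neither pole is it $C^{2,\alpha}$ for any $\alpha>0$.
\end{theorem}

Now take $d=1$ and return to the cluster. We label $(n_1,n_2)\in\Z^2$ by its \emph{column} $x=n_1-n_2$ and its \emph{level} $t=n_1+n_2$. A \emph{site} is thus a pair of integers $(x,t)$ with $x+t$ even, and particles step from $(x,t)$ to $(x\pm1,t+1)$. Each site accounts for area $2$, so we set
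\[
N=(2T)^{1/3},\qquad R_N(t)=NR(t/N^2),\qquad H_N=\{(Nx,N^2t):(x,t)\in H\}.
\]
For $0<\e<\tau/2$, let $\err_\e(T)$ be the least $y\ge0$ such that, for all sites with $\e N^2\le t\le(\tau-\e)N^2$,
\[
|x|<R_N(t)-y\quad\Longrightarrow\quad(x,t)\in A(T)\quad\Longrightarrow\quad|x|\le R_N(t)+y .
\]

\begin{theorem}\label{maxfluc} (Maximum fluctuation of the sides) Given $0<\e<\tau/2$ and $a<\infty$, there are positive constants $c$ and $C$ such that for large $T$, with probability at least $1-T^{-a}$,
\[
c\sqrt{\log T}\le\err_\e(T)\le C\sqrt{\log T}.
\]
In particular, such bounds hold almost surely for all large $T$.
\end{theorem}

To describe the front, run a Brownian motion $B$ backward in time from the pole $(0,\tau)$, and kill it at
\begin{equation}\label{sigma}
\sigma=\inf\{s>0:|B_s|>R(\tau-s)\}.
\end{equation}
Although it starts on $\partial H$, we will see that $\sigma>0$ almost surely. There is therefore a nontrivial Green's function $g$ with this pole,
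\[
g(x,t)\,dx=\pp(\sigma>\tau-t,\ B_{\tau-t}\in dx).
\]

\begin{theorem}\label{clt} (Fluctuation of the length) Let $\ell(T)$ be the highest level reached by $A(T)$. As $T\to\infty$,
\[
\frac{\ell(T)-\tau(2T)^{2/3}}{(2T)^{1/6}}
\]
converges in law to a centered gaussian of variance
\[
S^2=2\int_Hg^2-2\Big(\int_Hg\Big)^2,\qquad 0<S^2<\infty .
\]
\end{theorem}

\section{IDLA and the heat equation}\label{heuristic}

The reasoning in this section is formal, and nothing later depends on it.

If $\psi_t+\frac12\psi_{xx}=0$, integration by parts against $u$ gives the conservation law $\int_H\psi=\psi(0,0)$. On the lattice, as in \cite{JLS4}, the corresponding sum
\[
\sum_{a\in A(T)}\psi(a)-T\psi(0,0)
\]
is a martingale in $T$, with variance about $\sum_{A(T)}(\psi-\psi(0,0))^2$. The cluster therefore responds as if a white noise of unit strength had been added to $1_{H_N}$. This noise changes the odometer at $z$ by an amount whose variance is of order $\int G(z,\cdot)^2$, where $G$ is Green's function for $H_N$.

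If $z$ is at distance $y$ from a side, this integral is of order $y$. The odometer has slope of order $y$ there, so the level set through $z$ moves by only $y^{-1/2}$. The sides can thus be displaced appreciably only by local accidents. A displacement by $y$ requires about $y$ particles to make about $y$ unlikely steps each. This has probability $e^{-cy^2}$, which suggests a maximum of order $\sqrt{\log T}$.

At the front, $H$ is so blunt that the killing has little effect, and $G$ is comparable to the free heat kernel. The variance is then of order $\int_0^{N^2}s^{-1/2}ds\approx N$. Near the front the odometer decreases by one per level, so the length should fluctuate by $N^{1/2}\approx T^{1/6}$. This requires the front pole to be an irregular boundary point for the heat equation. It is so by a narrow margin, since by Theorem \ref{convex}(c) the profile comes as close as the curve in the law of the iterated logarithm.

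\section{Proof of Theorem \ref{convex}}\label{geometry}

We use the following comparison principle. If $w\ge0$ is bounded and continuous, $w_t-\frac12\Delta w\ge-1$, and $u\le w$ at some time $t_0>0$, then $u\le w$ at all later times. Indeed, $u-w$ is subcaloric where it is positive. Since $h-t\le u\le h$, this shows that \eqref{udef} has at most one solution, which must be radial in $x$. One obtains the solution by solving the parabolic obstacle problem \cite{Fr} with data $h(\cdot,t_0)$ at time $t_0$ and letting $t_0\to0$. Comparison with $(C-t)_+$ shows that $u$ vanishes after a finite time. Integrating \eqref{udef} in $x$ then shows that $H$ has volume $1$.

We work in the variables of the Appell transform, $y=x/t$ and $s=1/t$. Put
\[
v(y,s)=(u/h)(y/s,1/s).
\]

\begin{lemma}\label{logconcave}
The function $v(e^\rho y,e^{2\rho}s)$ is log concave in $(y,s,\rho)\in\R^d\times(0,\infty)\times\R$.
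\end{lemma}

The proof combines a product formula with Pr\'ekopa's theorem \cite{Pr}, that a marginal of a log concave function is log concave. This combination goes back to Brascamp and Lieb \cite{BL}. What the Appell variables add is that the absorption term becomes log convex in space and time jointly. For other convexity theorems in space and time, see \cite{Bor,FJ}.

\begin{proof}
Let $P_t$ be convolution in space with $h(\cdot,t)$. Let $0<t'<t$, $s=1/t$ and $s'=1/t'$. The position at time $t'$ of a Brownian bridge from $(0,0)$ to $(x,t)$, divided by $t'$, is gaussian with mean $x/t$ and covariance $(s'-s)I$. Hence
\begin{equation}\label{appell}
P_{t-t'}\big[h(\cdot,t')\,w(\cdot/t')\big](x)=h(x,t)\,(P_{s'-s}w)(x/t).
\end{equation}
Fix $\e>0$ and write $\kappa=e^{-(d+2)\rho}$. Define $v_0=1$ and
\[
v_{k+1}(y,s,\rho)=\Big(\big[P_\e v_k(\cdot,s+\e,\rho)\big](y)-f(y,s,\rho)\Big)_+,
\]
where
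\[
f(y,s,\rho)=\frac{\kappa\e}{s(s+\e)}\Big(\frac{2\pi}{s}\Big)^{d/2}e^{|y|^2/2s}.
\]
The function $f$ is log convex in $(y,s,\rho)$. If $w$ is log concave, then $f/w$ is convex on $\{w>0\}$, so $(w-f)_+=w\,(1-f/w)_+$ is log concave. By Pr\'ekopa's theorem and induction, every $v_k$ is log concave.

To identify the limit, let $u^\kappa(x,t)=e^{-d\rho}u(e^{-\rho}x,e^{-2\rho}t)$. This is the solution with unit mass and absorption rate $\kappa$, and
\[
(u^\kappa/h)(y/s,1/s)=v(e^\rho y,e^{2\rho}s).
\]
Fix $s$ and $\rho$, and put $t_j=1/(s+j\e)$ and $\e_j=t_j-t_{j+1}\le\e/s^2$. By \eqref{appell}, $h(x,t_0)v_k(x/t_0,s,\rho)=w_0(x)$, where
\[
w_k=h(\cdot,t_k),\qquad w_j=(P_{\e_j}w_{j+1}-\kappa\e_j)_+ .
\]
We claim that for $j=k,\dots,0$,
\[
w_j-\kappa t_k\le u^\kappa(\cdot,t_j)\le w_j+\kappa\e/s^2 .
\]
This is true for $j=k$. The left inequality passes from $j+1$ to $j$ because $u^\kappa(\cdot,t_j)\ge(P_{\e_j}u^\kappa(\cdot,t_{j+1})-\kappa\e_j)_+$. The right one does so by comparison, on $[t_{j+1},t_j]$, with the nonnegative function $P_{t-t_{j+1}}w_{j+1}-\kappa(t-t_{j+1})+\kappa\e/s^2$. Hence $v_k(y,s,\rho)\to v(e^\rho y,e^{2\rho}s)$ as $\e\to0$ and $k\e\to\infty$. Log concavity is preserved by pointwise limits.
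\end{proof}

\begin{proof}[Proof of (a)]
The function $t\log(u/h)=t\log v(x/t,1/t)$ is the perspective of the concave function $\log v$, so it is concave. The projective map $(y,s)\mapsto(y/s,1/s)$ takes segments in $\{s>0\}$ to segments. It therefore takes the convex set $\{v>c\}$ to a convex set. Finally, an open convex set of volume $1$ is bounded.
\end{proof}

Being radial and log concave in $y$, the function $v$ is nonincreasing in $|y|$. With $r=|x|$, this gives
\begin{equation}\label{radial}
-u_r/r\ge u/t>0\quad\text{in }H .
\end{equation}

Next we prove the first limit in (c). The lower bound follows from $u\ge h-t$. For the upper bound, let $(x,t)\in H$. The function
\[
u(x',t')-\frac{|x'-x|^2+t-t'}{d+1}
\]
is caloric in $H$, positive at $(x,t)$, and negative on $\partial H\cap\{t'\le t\}$. So it is positive somewhere on the parabolic boundary of the cylinder $|x'-x|^2\le t/2$, $t/2\le t'\le t$. At that point $h\ge u\ge ct$, which forces $|x|^2\le(d+2+o(1))\,t\log(1/t)$.

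\begin{proof}[Proof of (b)]
We use this case of the regularity theorem of Caffarelli, Petrosyan and Shahgholian \cite{CPS}. Let $(x_0,t_0)$ be a free boundary point of a local solution of our equation, such that every backward parabolic cylinder at this point meets $\{u>0\}$. If for all small $r$ the set $\{x:|x-x_0|<r,\ u(x,t_0-r^2)=0\}$ contains a ball of radius $r/4$, then the free boundary is a $C^\infty$ hypersurface near $(x_0,t_0)$.

By (a), $R$ is concave, hence locally Lipschitz in $(0,\tau)$. The hypothesis therefore holds whenever $0<t_0<\tau$, and $R$ is smooth.

Let $Y(s)=sR(1/s)$, so that $\{v>0\}=\{s>1/\tau,\ |y|<Y(s)\}$. By Lemma \ref{logconcave}, $e^{-\rho}Y(e^{2\rho}s)$ is concave in $(s,\rho)$. If $Y''(s)=0$, its Hessian at $(s,0)$ has a zero diagonal entry, so the mixed derivative $Y'(s)+2sY''(s)$ vanishes as well. But $Y'>0$, since $Y$ is concave and tends to infinity by the first limit in (c). Thus $R''(1/s)=s^3Y''(s)<0$.
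\end{proof}

By Schauder theory, $u$ is smooth up to the lateral boundary $\partial H\cap\{0<t<\tau\}$. Since $u$ and $\nabla u$ vanish there, we have $u_t=0$ and $D^2u=2\nu\otimes\nu$ there, with $\nu=x/|x|$. It follows that $u_t$ is locally Lipschitz in $\R^d\times(0,\tau)$. By the maximum principle, $u_t$ is bounded for $t\ge\tau/2$.

\begin{lemma}\label{pole} (The front pole)
\begin{enumerate}[(i)]
\item $u(0,\tau-s)\ge s$, and $R(\tau-s)^2/s\to\infty$ as $s\downarrow0$.
\item For fixed $a$, we have $u_t(x,\tau-s)\to-1$ and $D^2u(x,\tau-s)\to0$ as $s\downarrow0$, uniformly in $|x|\le a\sqrt s$.
\item $\liminf_{s\downarrow0}R(\tau-s)^2/(s\log\log(1/s))\le2$.
\item The time $\sigma$ in \eqref{sigma} is almost surely positive. As $\delta\downarrow0$, the point at which the path $(B_s,\tau-\delta-s)$ leaves $H$ converges almost surely to $(B_\sigma,\tau-\sigma)$.
\end{enumerate}
\end{lemma}

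For $d=1$ our equation is the oxygen consumption problem of \cite{CG}, an integrated form of the supercooled Stefan problem. Herrero and Vel\'azquez \cite{HV} found extinction profiles with an iterated logarithm in that setting.

\begin{proof}
(i) The first claim follows from \eqref{radial} and comparison with functions $(C-t)_+$. The function $(-u_{x_1x_1})_+$ is continuous and subcaloric in $\R^d\times(0,\tau)$ and vanishes off $H$. Its maximum $m(t)$ over $x$ is therefore nonincreasing, and
\[
m(\tau-s/2)\le m(\tau-s)\,\sup_x\pp\big(|x+B_{s/2}|\le R(\tau-s)\big).
\]
If $R(\tau-s)^2/s$ were bounded along a sequence $s\to0$, we would conclude that $m(t)\to0$ as $t\to\tau$. This is impossible, because Taylor's formula along the $x_1$ axis gives $m(\tau-s)R(\tau-s)^2/2\ge u(0,\tau-s)\ge s$.

(ii) The functions $r^{-2}u(rx,\tau+r^2t)$, $t<0$, have uniformly bounded time derivatives and lie between $0$ and $C|t|$. By (i), their positivity sets exhaust $\{t<0\}$ as $r\to0$. Along subsequences they converge smoothly on compact sets to solutions of $w_t-\frac12\Delta w=-1$ in $\{t<0\}$. The bounded ancient caloric function $w_t$ is constant, and $|w|\le C|t|$. Hence $w=-t$.

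(iii) Regard $q=-u_r/r$ as a radial function on $\R^{d+2}$. It is caloric in $\{r<R(t)\}$, and positive there by \eqref{radial}. Put $\omega(s)=(2s\log\log(1/s))^{1/2}$. If (iii) fails, there are $\eta,s_0>0$ with $R(\tau-s)\ge(1+\eta)^2\omega(s)$ for $s\le s_0$. Decrease $s_0$ so that $\omega$ increases on $(0,s_0]$, and so that Brownian motion in $\R^{d+2}$ has modulus at most $(1+\eta)\omega(s)$ for all $s\le s_0$ with probability at least $1/2$. This is possible by the law of the iterated logarithm. Running this motion backward from $(0,\tau-\delta)$ gives
\[
q(0,\tau-\delta)\ge\tfrac12\min\{q(r,\tau-s_0):r\le R(\tau-s_0)/(1+\eta)\}>0
\]
for every $\delta<s_0$. But $q(0,\tau-\delta)\to0$ by (ii).

(iv) The caloric function $-u_t$ is bounded in $H\cap\{t\ge\tau/2\}$, vanishes on the lateral boundary, and tends to $1$ along the axis. So, for small $\delta$, the path $(B_s,\tau-\delta-s)$ stays in $H$ down to time $\tau/2$ with probability at least $c>0$. Letting $\delta\to0$ gives $\pp(\sigma\ge\tau/2)\ge c$, and Blumenthal's zero-one law gives $\sigma>0$ almost surely.

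By (iii) and concavity, $R$ decreases strictly to $0$ near $\tau$. Thus $|B_s|\le R(\tau-s)<R(\tau-\delta-s)$ when $s$ and $\delta$ are small. Away from the poles $R$ is Lipschitz, so Brownian motion crosses the boundary as soon as it touches it. These two facts give the convergence of the exit points.
\end{proof}

This completes the proof of (c). Near either pole, $\partial H$ is the graph over the horizontal plane of a radial convex function. By (c), this function is $o(|x|^2)$ but is not $O(|x|^{2+\alpha})$ for any $\alpha>0$. The last assertions of Theorem \ref{convex} follow. \qed

\section{Obstacle problems}\label{obstacle}

From now on $d=1$, $A=A(T)$, and
\[
\lambda=\sqrt{\log T}.
\]
An event holds \emph{with high probability} if, for any given $a$, it has probability at least $1-T^{-a}$ for large $T$, when the constants in its description are chosen according to $a$. Estimates at individual sites are asserted for levels $t\le3\tau N^2$. We measure distance by $\|(x,t)\|=\max(|x|,|t|^{1/2})$, and write $Q(z,m)$ for the set of sites within distance $m$ of $z$.

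Let $p(x,t)$ be the probability that simple random walk from $0$ is at $x$ at time $t$, with $p=0$ for $t<0$. It is the fundamental solution of
\[
\LL f(x,t)=f(x,t)-\tfrac12\big[f(x-1,t-1)+f(x+1,t-1)\big].
\]
Let $X_k$ be an auxiliary walk that starts at $z$ and steps by $(\pm1,-1)$. We write $\ee_z$ for the average over this walk alone, the cluster being held fixed. For a bounded stopping time $\nu$,
\begin{equation}\label{dynkin}
f(z)=\ee_z\Big[f(X_\nu)+\sum_{k<\nu}\LL f(X_k)\Big].
\end{equation}

We begin with the deterministic error. Define
\[
\f=h*1_{H_N},\qquad U(x,t)=N^2u(x/N,t/N^2)=2Th-\f,\qquad V=Tp-\f .
\]
Let $D$ consist of the origin and the sites in $H_N$, and put
\[
\chi(x,t)=\int_{-1}^1(1-|y|)\,1_{H_N}(x+y,t-1)\,dy,\qquad e=\LL\f-\chi .
\]
Since $\frac12\f_{xx}=\f_t-1_{H_N}$, the error $e$ is a difference of two averages of $\f_t$:
\begin{equation}\label{eformula}
e(x,t)=\int_0^1\f_t(x,t-s)\,ds-\int_{-1}^1(1-|y|)\f_t(x+y,t-1)\,dy .
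\end{equation}
Errors of this kind arise in the binomial approximation of optimal stopping problems \cite{Lam}. Here convexity controls them up to and including the poles. Let $\nu_D$ and $\nu_A$ be the first times $k\ge0$ at which $X_k$ is outside $D$ and $A$, respectively.

\begin{lemma}\label{consistency}
\begin{enumerate}[(i)]
\item $\sum_z|e(z)|\le CN\log N$, and $\ee_z\sum_k|e(X_k)|\le C\lambda^4$ for all $z$.
\item $\ee_z\sum_{k<\nu_D}(1-\chi(X_k))\le4$.
\item $V\ge-C\lambda^4$ everywhere, and $|V|\le C\lambda^4$ off $D$. For $t\ge\e N^2$, $|V-U|\le C_\e$.
\end{enumerate}
Parts (i) and (ii) remain true if $H_N$ is translated in time by at most $N$.
\end{lemma}

\begin{proof}
By convexity, $H_N=\{(y,t):y\in I,\ \alpha(y)<t<\beta(y)\}$ for an interval $I$ of length $O(N)$. Therefore
\[
\f_t(x,t)=\int_I\big[h(x-y,t-\alpha(y))-h(x-y,t-\beta(y))\big]\,dy .
\]
By \eqref{eformula}, $e$ is given by the same formula with $h$ replaced by
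\[
J(x,t)=\int_0^1h(x,t-s)\,ds-\int_{-1}^1(1-|y|)h(x+y,t-1)\,dy .
\]
This kernel vanishes for $t\le0$. For $t>0$,
\[
|J(x,t)|\le C(1+t)^{-3/2}\exp\big(-cx^2/(1+t)\big).
\]
For $t\le2$ each integral satisfies this bound, and for $t>2$ it follows from Taylor's formula. Fix $w=(y,t')\in\partial H_N$. Summing one level at a time, and using the gaussian upper bound for $p$, we obtain
\[
\sum_{z'}|J(z'-w)|\le C\log N,\qquad
\sum_{z'}p(z-z')|J(z'-w)|\le\frac{C\log N}{1+|x-y|}
\]
for $z=(x,t)$. In the second bound we used $\sup_{s\ge1}s^{-1/2}e^{-cx^2/s}\le C/(1+|x|)$. Integration over $y\in I$ gives (i).

If $\chi(x,t)<1$, then by convexity one of $(x\pm1,t-1)$ lies outside $H_N$. Apart from two levels next to the origin, each visit to such a site is thus followed by an exit from $D$ with probability at least $1/2$. This gives (ii).

For (iii), recall that $0\le\f\le\min(t,2Th)$ for $t\ge0$, with $\f=2Th$ off $H_N$. By Stirling's formula, $p\le Ch$ at all sites other than the origin, and
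\[
p=2h\exp\big(O(1/t+x^4/t^3)\big)\qquad(t\ge1,\ |x|\le t/2).
\]
The first two claims are immediate if $t\le C\lambda^4$. They are also immediate if $x^2>8t\log T$, since $Tp$ and $\f$ are then bounded. In the remaining case $Tp=2Th\,(1+O(\lambda^4/t))$, and they follow from $\f\le t$. The last claim follows from $|p-2h|\le Ct^{-3/2}$.
\end{proof}

We turn to the random error. Let $\uu(z)$ be the number of particles that leave $z$, and define
\[
\Phi(z)=\sum_{a\in A}p(z-a),\qquad W=\uu+\Phi-Tp .
\]
Then $\LL\Phi=1_A$, and $\Phi\le Tp+W$ with equality off $A$. So $\Phi$ solves a lattice obstacle problem in which all of the randomness is carried by the perturbation $W$ of the obstacle. The difference $F=\Phi-\f$ satisfies
\begin{equation}\label{F}
F=W+V-\uu,\qquad \LL F=1_A-\chi-e .
\end{equation}

Let $a_j$ be the site at which particle $j$ settles, and put
\[
\xi_j(z)=1_{\{\text{particle $j$ leaves $z$}\}}+p(z-a_j).
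\]
Evaluate $p(z-\cdot)$ along the path of particle $j$, stopping when it settles or reaches the level of $z$. This is a martingale with final value $\xi_j(z)\in[0,1]$. Hence, given the earlier particles, $\xi_j(z)$ has mean $p(z)$, and
\[
W(z)=\sum_{j=1}^T\big(\xi_j(z)-p(z)\big).
\]
These are caloric versions of the martingales of \cite{JLS}.

\begin{lemma}\label{martingale}
For $|\theta|\le1/2$ and all $z,z'$,
\begin{equation}\label{exp}
\ee\exp\Big(\theta\big(W(z)-W(z')\big)-C\theta^2\big(\|z-z'\|+\uu(z)+\uu(z')\big)\Big)\le1 .
\end{equation}
With high probability, for all $z,z'$,
\begin{align}
|W(z)-W(z')|&\le C\lambda\big(\lambda^2+\|z-z'\|+\uu(z)+\uu(z')\big)^{1/2},\label{Wdiff}\\
|W(z)|&\le C\lambda\big(N+\uu(z)\big)^{1/2}.\label{Wsize}
\end{align}
\end{lemma}

\begin{proof}
Let $Y_j=\xi_j(z)-\xi_j(z')$. Since $\exp(y-y^2)\le1+y$ for $|y|\le1/2$, the conditional mean of $\exp(\theta Y_j-\theta^2Y_j^2)$ is at most $\exp(\theta(p(z)-p(z')))$. The sites $a_j$ are distinct, so
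\[
\sum_jY_j^2\le3\uu(z)+3\uu(z')+3\sum_a\big(p(z-a)-p(z'-a)\big)^2 .
\]
Write $z-z'=(x,t)$, with $t\ge0$ say. By Plancherel's theorem, the last sum is at most
\[
C\sqrt t+C\int_{-\pi/2}^{\pi/2}\frac{|1-e^{ix\omega}\cos^t\omega|^2}{\sin^2\omega}\,d\omega\le C\|z-z'\|.
\]
This proves \eqref{exp}. The $\xi_j$ vanish for $|x|>t$, so only polynomially many different martingales occur. Markov's inequality and a union bound over these and over dyadic values of $\theta$ give \eqref{Wdiff}. The same argument gives \eqref{Wsize}, because $\sum_j\xi_j(z)^2\le\uu(z)+CN$.
\end{proof}

The next lemma is the parabolic form of the thin tentacles lemma, Lemma A of \cite{JLS}. The division into blocks is taken from their proof.

\begin{lemma}\label{tentacles} (Thin tentacles)
There are absolute constants $b,c,C>0$ such that for every integer $1\le m<\|z\|$,
\[
\pp\{z\in A\ \text{and}\ \#(A\cap Q(z,m))\le bm^3\}\le Ce^{-cm^2}.
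\]
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Fix a small $\e>0$, and then $b$ much smaller than $\e$. Shell $j$ consists of the sites $a$ with $\lceil\|a-z\|\rceil=j$. A step changes the shell index by at most one. So, on the event in question, each of the shells $1,\dots,m$ meets $A$.

Starting from shell $m$ and moving inward, group the shells into blocks. Each block takes the least number $\beta\ge1$ of shells for which it contains at most $\e\beta^3$ sites of $A$. Stop when the total width exceeds $m/2$. By the choice of $b$, all widths are at most $m/16$. A block of width $\beta_i$ contains $n_i\ge\beta_i$ sites of $A$, so by minimality
\[
\beta_i\ge\e^{-1/2},\qquad \e\beta_i^3/8\le n_i\le\e\beta_i^3 .
\]
Give the label $0$ to the first block whose successor is at least half as wide as itself. The blocks up to this one have total width at most $m/8$. Discard the earlier blocks, and label the later ones $1,\dots,k$. Then $n_0\le64n_1$, and by H\"older's inequality
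\[
\frac m4\le\sum_{i=1}^k\beta_i\le\Big(\sum_{i=1}^ki\beta_i^3\Big)^{1/3}(4k)^{1/3}.
\]
Since $k\le m$, we conclude that
\begin{equation}\label{blocks}
\sum_{i=1}^kin_i\ge c\e m^2,\qquad \sum_{i=0}^kn_i\le65\sum_{i=1}^kin_i .
\end{equation}

Now fix in advance one of the at most $2^{m+1}$ possible families of blocks. A \emph{trial} begins when a particle first reaches the middle shell of a block, provided the block then has at most $\e\beta^3$ occupied sites. It succeeds if the particle settles before leaving the block, and fails otherwise.

Put $j=\lfloor\beta^2/10^4\rfloor$. By Kolmogorov's inequality, the walk leaves the block within $j$ steps with probability at most $1/1000$. Since $p(x,t)\le Ct^{-1/2}$, the expected number of these $j$ steps that land on occupied sites of the block is at most $j/1000+C\e\beta^3j^{-1/2}$. For small $\e$ this is at most $j/500$. So, given the past, a trial fails with probability less than $1/100$.

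Suppose our event occurs and produces this family of blocks. A particle that settles in block $i$ has failed a trial in each of the blocks $0,\dots,i-1$. By \eqref{blocks}, there are at least $c\e m^2$ trials, and at least $1/66$ of them fail. By Azuma's inequality, summed over the number of trials, this has probability at most $Ce^{-cm^2}$. This bound absorbs the factor $2^{m+1}$.
\end{proof}

It follows that, with high probability,
\begin{equation}\label{dense}
\#(A\cap Q(z,m))\ge bm^3/2\qquad\text{whenever $z\in A$ and $C\lambda\le m<\|z\|$.}
\end{equation}

\begin{lemma}\label{global}
For every $z$,
\begin{equation}\label{sandwich}
\ee_zW(X_{\nu_A})-C\lambda^4\le F(z)\le\ee_zW(X_{\nu_D})+C\lambda^4 .
\end{equation}
With high probability,
\begin{equation}\label{crude}
|F|\le C\lambda\sqrt N,\qquad|\uu-V|\le C\lambda(N+\uu)^{1/2},
\end{equation}
and every site of $A$ is within distance $N^{2/5}$ of $H_N$.
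\end{lemma}

\begin{proof}
By \eqref{F} and Lemma \ref{consistency}(iii), we have $\LL F\ge-e$ on $A$, and $F\ge W-C\lambda^4$ off $A$. Likewise $\LL F\le1-\chi-e$ on $D$, and $F\le W+C\lambda^4$ off $D$. So \eqref{sandwich} follows from \eqref{dynkin} and Lemma \ref{consistency}(i), (ii).

Off $A$ we have $\uu=0$, so \eqref{Wsize} and \eqref{sandwich} give $F\ge-C\lambda\sqrt N$ everywhere. Off $D$ it follows that $\uu=W+V-F\le C\lambda(N+\uu)^{1/2}$. Thus $\uu$ and $|W|$ are at most $C\lambda\sqrt N$ off $D$. The other half of \eqref{sandwich} now gives the first bound in \eqref{crude}, and the second follows from \eqref{F} and \eqref{Wsize}.

Let $m=N^{2/5}$. Suppose that a particle gets farther than $m$ from $H_N$, and let $z\in A$ be the first site at which it does. Take a cutoff $\zeta\ge0$ that equals $1$ on $Q(z,m/4)$, is supported in $Q(z,m/2)$, and satisfies $|\LL^*\zeta|\le Cm^{-2}$. Since $\chi=0$ on its support, summation by parts gives
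\[
\#(A\cap Q(z,m/4))\le\sum\zeta\,(\LL F+e)\le Cm\lambda\sqrt N+CN\log N=o(m^3).
\]
This contradicts \eqref{dense}.
\end{proof}

\section{Proof of Theorem \ref{maxfluc}}\label{sides}

Constants in this section depend on $\e$. On the levels $\e N^2/4\le t\le(\tau-\e/4)N^2$, the smoothness of $u$ up to the boundary and \eqref{eformula} give
\[
|R_N'|\le C/N,\qquad|e|\le C/N,\qquad c\,(R_N(t)-|x|)_+^2\le U\le C(R_N(t)-|x|)_+^2 .
\]
A \emph{window} is a set of $L=\lfloor c_0N\rfloor$ consecutive levels in this range, with $c_0\le1$ chosen so that $L<R_N/2$ throughout. Within a window, $R_N$ varies by $O(1)$. This lets us treat the boundary as a straight line and use reflection. For the two upper bounds we assume \eqref{Wdiff}, \eqref{dense} and the conclusions of Lemma \ref{global}. By symmetry it is enough to consider the right side of the cluster.

Take sites $z=(x,t)$ and $z'=(x+2y,t)$ with $x\ge0$ and $y\ge\lambda$, and an integer $r=R_N(t)+O(1)$. For $a=(x_a,t_a)$ let
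\[
K(a)=p(z-a)-p(z'-a).
\]
To the left of column $x+y$, this is the transition kernel of the walk from $z$ killed on that column. It is odd under reflection in that column. So $K\ge0$ on the left and $K\le0$ on the right. The sum of $|K|$ over any column is at most $2y$, and its sum over level $t-L$ is at most $Cy/\sqrt L$.

Apply \eqref{dynkin} to $F$ at $z$ and $z'$, with $\nu=L$, and subtract. By \eqref{crude}, level $t-L$ contributes $O(\lambda y)$. The error $e$ contributes $O(1)$. In the window, on the support of $K$, the function $\chi$ differs from $1_{\{x_a\le r\}}$ in only $O(1)$ columns, which contribute $O(y)$. Using \eqref{F} and $V=U+O(1)$, we arrive at
\begin{multline}\label{reflect}
(\uu-U)(z)-(\uu-U)(z')+\sum_{t-L<t_a\le t}K(a)\big(1_A(a)-1_{\{x_a\le r\}}\big)\\
=W(z)-W(z')+O(\lambda y).
\end{multline}

\medskip\noindent\emph{The inner bound.}
Let $\e N^2/2\le t\le(\tau-\e/2)N^2$ and $r=\lfloor R_N(t)\rfloor$. Suppose that $z=(r-y,t)$ is vacant, where $\lambda\le y\le r$. Then $z'=(r+y,t)$, and $\uu(z)=U(z')=0$. Every term of the sum in \eqref{reflect} is nonpositive. By \eqref{Wdiff},
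\[
cy^2+\uu(z')\le U(z)+\uu(z')\le C\lambda y+C\lambda\,\uu(z')^{1/2}.
\]
Hence $y\le C\lambda$.

\medskip\noindent\emph{The outer bound.}
Let $y(t)$ be the largest value of $(|x|-R_N(t))_+$ over the sites of $A$ on level $t$. By Lemma \ref{global}, $y(t)\le2N^{2/5}$. Suppose that $y(t_0)\ge C_1\lambda$, where $\e N^2\le t_0\le(\tau-\e)N^2$ and $C_1$ is large. If $y(t)>2y(t_0)$ for some $t$ within $N$ of $t_0$, move to that level and repeat. After $O(\log N)$ moves we reach a level $t_1$ such that
\[
y:=\lceil y(t_1)\rceil\ge C_1\lambda,\qquad y(t)\le2y\quad\text{for }|t-t_1|\le N .
\]
Let $w\in A$ be a site that attains $y(t_1)$, say on the right, and let $r=\lfloor R_N(t_1)\rfloor$. Take $z=(r+3y,t)$ and $z'=(r+5y,t)$, where $t$ is $t_1+y^2$ or $t_1+y^2+1$ according to parity.

Both $\uu$ and $U$ vanish at $z$ and $z'$. In the window, $K\ge0$ on $A$, and the vacant sites with $x_a\le r$ and $K(a)\ne0$ lie in $O(\lambda)$ columns, by the inner bound. So \eqref{reflect} and \eqref{Wdiff} give
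\[
\sum_{a\in A,\ x_a>r,\ t-L<t_a\le t}K(a)\le C\lambda y .
\]
The box $Q(w,y/4)$ lies in the window, to the right of column $r$. On it $K\ge c/y$, by the local central limit theorem. By \eqref{dense}, the sum is at least $cy^2$. Thus $y\le C\lambda$ with $C$ independent of $C_1$, which is a contradiction for large $C_1$.

\medskip\noindent\emph{The lower bound.}
As in \cite{AG3}, we show that there are many opportunities to force a tentacle. The occupation of the levels up to $t$ depends only on the first $t$ steps of the walks. Given these steps, the particles that leave level $t$ take independent fair steps.

Let $m=\lfloor c_1\lambda\rfloor$, with $c_1$ so small that $2^{-(22m)^2}\ge N^{-1/4}$. Put $t_0=\lfloor\tau N^2/2\rfloor$, $r=\lfloor R_N(t_0)\rfloor$ and $x_0=r-20m$. Call a level $t\in[t_0,t_0+L)$ \emph{loaded} if $(x_0,t)$ is a site with $\uu(x_0,t)\ge22m$.

If at least $k$ particles leave a site, then with conditional probability at least $2^{-k}$, at least $k$ of them step right. In that case at least $k-1$ particles leave the next site. So from a loaded level $t$, the site $(r+2m,t+22m)$ becomes occupied with conditional probability at least $N^{-1/4}$, and then $\err_\e(T)>m$. Make such an attempt at successive loaded levels at least $22m$ apart. The probability that there are $N^{2/5}$ attempts and that all of them fail is at most $\exp(-N^{3/20})$.

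It remains to show that there are this many attempts when $\err_\e(T)\le m$, outside an event of negligible probability. In this case the levels $t_0+1,\dots,t_0+L$ contain at least $9mL$ occupied sites to the right of column $x_0$. By \eqref{crude}, $\uu\le C\lambda\sqrt N$ for $x\ge x_0$ and $t_0\le t\le t_0+L$. So only $o(mL)$ particles leave level $t_0$ to the right of $x_0$. There must therefore be at least $8.5mL$ steps to the right from column $x_0$ on the levels in $[t_0,t_0+L)$.

The steps from this column, listed in order of level, are fair coin tosses. So with high probability there are at least $16mL$ of them in all. The column has at most $L/2+1$ sites on these levels, and hence the levels that are not loaded account for at most $12mL$ steps. This leaves at least $4mL/(C\lambda\sqrt N)\ge c\sqrt N$ loaded levels, which is enough. The almost sure statement follows from the Borel--Cantelli lemma. \qed

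\section{Proof of Theorem \ref{clt}}\label{front}

We will show that near the front, $\uu$ is a translate of $U$ in time, up to an error $o(\sqrt N)$. The size of the translation is the final value of a martingale.

The first task is to remove the factor $\lambda$ from the estimates on $W$. Let $C_0=1+\max R$, and define the deterministic set of sites
\[
\ZZ=\{(x,t):|x|\le C_0N,\ -1\le t\le3\tau N^2,\ V(x,t)\le N^{3/4}\}.
\]
By Lemma \ref{consistency} and \eqref{crude}, with high probability $\ZZ$ contains every site of this box that is outside $A$ or outside $D$, and $\uu\le2N^{3/4}$ on $\ZZ$.

\begin{lemma}\label{chaining}
There is a tight family of random variables $M=M_T\ge1$ such that for $z,z'\in\ZZ$,
\[
|W(z)|\le M\sqrt N,\qquad|W(z)-W(z')|\le M\sqrt N\Big(\big(\|z-z'\|/N\big)^{1/4}+N^{-1/16}\Big).
\]
\end{lemma}

\begin{proof}
For $1\le2^j\le N^{1/4}$, choose a $2^{-j}N$-net of $\ZZ$ with at most $C8^j$ points. Consider the pairs of points in the nets $j-1$ and $j$ that are at distance at most $4\cdot2^{-j}N$. There are at most $C64^j$ such pairs. Apply \eqref{exp} with $\theta=\pm2^{3j/4}N^{-1/2}$. On the event that $\uu\le2N^{3/4}$ on $\ZZ$, the increment of $W$ across a given pair exceeds $a2^{-j/4}\sqrt N$ with probability at most $2\exp(-(a-C)2^{j/2})$. The sum of these bounds over all pairs and all $j$ tends to $0$ as $a\to\infty$, uniformly in $T$. By \eqref{Wdiff}, passing from a point of $\ZZ$ to the finest net changes $W$ by $O(\lambda N^{3/8})$. Summing along chains gives the second inequality. The first follows because $W=0$ on level $-1$.
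\end{proof}

We work on the event that $M\le\lambda$ and that the earlier estimates hold. Its probability tends to $1$. Fix a small $\delta>0$. We write $o(1)$ for a deterministic quantity that tends to $0$ as $T\to\infty$ with $\delta$ fixed. We write $o_\delta$ for one that tends to $0$ when first $T\to\infty$ and then $\delta\to0$.

Let $z_*$ and $z_\delta=(0,t_\delta)$ be sites of column $0$ nearest to $(0,\tau N^2)$ and $(0,(\tau-\delta)N^2)$. Define
\[
Z=N^{-1/2}\big(W(z_*)-\ee_{z_\delta}W(X_{\nu_D})\big),\qquad U^Z(x,t)=U(x,t-Z\sqrt N).
\]
Then $|Z|\le2M$. Set
\begin{equation}\label{G}
G=Tp-\Phi-U^Z+W(z_*)=\uu-U^Z-\big(W-W(z_*)\big).
\end{equation}

\begin{lemma}\label{shift}
At all sites with $|x|\le\sqrt\delta N$ and $|t-\tau N^2|\le N^{2/3}$,
\[
|G|+|\uu-U^Z|\le o_\delta M\sqrt N .
\]
\end{lemma}

\begin{proof}
We first show that for $z$ on level $t_\delta$ with $|x|\le C_0N$,
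\begin{equation}\label{linear}
|F(z)-\ee_zW(X_{\nu_D})|\le o(1)M\sqrt N .
\end{equation}
Fix $\e<\delta$. Suppose that the first of the exits from $A$ and $D$ occurs above level $2\e N^2$. By Theorem \ref{maxfluc}, the walk then has $|x|\ge R_N-C\lambda$. With probability $1-o(1)$, in the next $N$ steps it stays within distance $N^{3/4}$ and visits a site outside both sets. If instead both exits occur below level $2\e N^2$, then by Lemma \ref{global} both are within $(R(2\e)+\sqrt{2\e}+o(1))N$ of the origin, for small $\e$. Since $\e$ is arbitrary, $\|X_{\nu_A}-X_{\nu_D}\|/N\to0$ in probability, uniformly in $z$. Both exit points lie in $\ZZ$, so \eqref{linear} follows from \eqref{sandwich} and Lemma \ref{chaining}.

Now $G=V-U^Z-F+W(z_*)$ and $V=U+O(1)$. For the same sites $z$, it follows that, up to an error of at most $o(1)M\sqrt N$,
\[
G(z)=Z\sqrt N\,\big(1+u_t(x/N,\tau-\delta)\big)+\ee_{z_\delta}W(X_{\nu_D})-\ee_zW(X_{\nu_D}).
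\]
This is $O(M\sqrt N)$. For fixed $a$ and $|x|\le a\sqrt\delta N$, it is at most $o_\delta M\sqrt N$ in absolute value. For the first term we use Lemma \ref{pole}(ii). For the other two, Lemma \ref{pole}(i) shows that mirror-coupled walks from $z$ and $z_\delta$ meet before leaving $D$ with probability $1-o_\delta$.

Next start the walk at a site $z$ as in the statement. It reaches level $t_\delta$ outside $|x|\le a\sqrt\delta N$ with probability $O(a^{-2})$. Hence, if $k$ is the number of steps to that level,
\begin{equation}\label{bottom}
\ee_z\big[\,|G(X_k)|\ ;\ X_k\text{ has }|x|\le C_0N\big]\le o_\delta M\sqrt N .
\end{equation}
Above level $t_\delta$ we have $T\LL h=O(N^{-2})$, and so
\[
\LL G=-1_A+\chi^Z+e^Z+O(N^{-2}),
\]
where $\chi^Z$ and $e^Z$ belong to the translated heat ball $\{U^Z>0\}$. We apply \eqref{dynkin} twice.

First stop the walk when it leaves $A$ or reaches level $t_\delta$. Before that time $\LL G\le e^Z+O(N^{-2})$, and the expected sum of these terms is $O(\lambda^4)$ by Lemma \ref{consistency}. An exit point above level $t_\delta$ lies in $\ZZ$, has $\uu=0$, and by Lemma \ref{global} is within $o_\delta N$ of $z_*$. So $G\le o_\delta M\sqrt N$ there, by \eqref{G} and Lemma \ref{chaining}. Together with \eqref{bottom}, this gives $G(z)\le o_\delta M\sqrt N$.

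Then stop the walk when it leaves $\{U^Z>0\}$ or reaches level $t_\delta$. Before that time $\LL G\ge-(1-\chi^Z)+e^Z-O(N^{-2})$, and Lemma \ref{consistency} applies again. At an exit point $U^Z=0$, so $U\le CM\sqrt N$ because $u_t$ is bounded. The point therefore lies in $\ZZ$, within $o_\delta N$ of $z_*$, and $G\ge-o_\delta M\sqrt N$ there. Thus $G(z)\ge-o_\delta M\sqrt N$.

Finally, $U(z)\le CN^{2/3}$, so $z\in\ZZ$. The bound on $\uu-U^Z$ follows from \eqref{G}.
\end{proof}

\begin{lemma}\label{length}
For every $\eta>0$, we have $\pp\big(|\ell(T)-\tau N^2-Z\sqrt N|>3\eta\sqrt N\big)=o_\delta$.
\end{lemma}

\begin{proof}
Let $t^*=\tau N^2+Z\sqrt N$. At a site of column $0$ nearest to level $t^*-2\eta\sqrt N$, Lemma \ref{pole}(i) gives $U^Z\ge\eta\sqrt N$. By Lemma \ref{shift}, this site is occupied unless $o_\delta M\ge\eta$.

Conversely, suppose that $\ell(T)>t^*+3\eta\sqrt N$. Then $A$ contains a site $w$ on level $\lceil t^*+2\eta\sqrt N\rceil$. By Lemma \ref{global}, its column is $o(N)$. Let $m=\lfloor(\eta\sqrt N)^{1/2}/2\rfloor$, and apply \eqref{dynkin} at $z=w+(0,2m^2)$ with $\nu=4m^2$. The walk stays in the region of Lemma \ref{shift} and above level $t^*+1$, where $\LL G=-1_A$. On $Q(w,m)$ we have $p(z-\cdot)\ge c/m$. By \eqref{dense},
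\[
cm^2\le\ee_zG(X_\nu)-G(z)\le o_\delta M\sqrt N .
\]
So once again $o_\delta M\ge c\eta$. Since $M$ is tight, this event has probability $o_\delta$.
\end{proof}

It remains to find the limit law of $Z$. Put
\[
Y_j=\xi_j(z_*)-\ee_{z_\delta}\xi_j(X_{\nu_D}),\qquad\psi(a)=p(z_*-a)-\ee_{z_\delta}p(X_{\nu_D}-a).
\]
Because $D$ is deterministic,
\begin{equation}\label{Zsum}
Z\sqrt N=\sum_{j=1}^T\big(Y_j-\psi(0)\big)
\end{equation}
is a sum of martingale differences bounded by $2$. Moreover $|Y_j-\psi(a_j)|\le1$, and
\[
\sum_j|Y_j-\psi(a_j)|\le\uu(z_*)+\ee_{z_\delta}\uu(X_{\nu_D})\le4N^{3/4}.
\]

Let $\zeta_\delta$ be the point at which $(B_s,\tau-\delta-s)$ leaves $H$, and let
\[
g_\delta(a)=h\big((0,\tau)-a\big)-\ee\,h(\zeta_\delta-a).
\]
Regard functions on sites as step functions, with cells of area $2$. Then $\frac N2\psi(Nx,N^2t)\to g_\delta(x,t)$ in $L^2$ on bounded sets. Indeed, the rescaled exit point converges in law to $\zeta_\delta$ by Donsker's theorem. The local central limit theorem gives convergence of the kernels at time lags above $\e N^2$. The smaller lags contribute only $O(\sqrt\e)$ to the square of the norm.

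By Theorem \ref{maxfluc} and Lemma \ref{global}, the rescaled cluster stays in a bounded set and converges in measure to $H$. Therefore, in probability,
\[
\frac1N\sum_jY_j^2\to2\int_Hg_\delta^2,\qquad\frac1{N^2}\sum_jY_j\to\int_Hg_\delta .
\]
By \eqref{Zsum}, the second limit is also the limit of $T\psi(0)/N^2$. Since $T=N^3/2$, we obtain
\[
\frac1N\sum_j\big(Y_j-\psi(0)\big)^2\to S_\delta^2:=2\int_Hg_\delta^2-2\Big(\int_Hg_\delta\Big)^2 .
\]
The martingale central limit theorem \cite[Theorem 3.2]{HH} says that if the differences in a martingale array tend uniformly to $0$, and the sum of their squares tends in probability to a constant, then their sum tends in law to a centered gaussian with that variance. So $Z$ tends to a gaussian of variance $S_\delta^2$.

The map $z\mapsto h(z-\cdot)$ is continuous from $\R^2$ to $L^2(H)$. By Lemma \ref{pole}(iv), as $\delta\to0$ the functions $g_\delta$ converge in $L^2(H)$ to
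\[
h\big((0,\tau)-\cdot\big)-\ee\,h\big((B_\sigma,\tau-\sigma)-\cdot\big).
\]
By the strong Markov property this function is $g$. Hence $S_\delta^2\to S^2<\infty$, and Lemma \ref{length} gives the convergence in law.

Since $H$ has area $1$, the variance $S^2$ can vanish only if $g$ is constant on $H$. But as $t\to\tau$ we have $\int g(x,t)\,dx=\pp(\sigma>\tau-t)\to1$, while the width of $H$ tends to $0$. So $S^2>0$. \qed

\section{Further remarks and questions}

The numerical evidence reported in \cite{JLS4} concerns log concavity of $u/h$ in the original variables $(x,t)$. We have not proved that statement. Theorem \ref{convex} gives log concavity of $(u/h)^t$, which has the same consequences for $H$. Along a line parametrized by $t$, it implies that $\log(u/h)$ has nonpositive second derivative wherever it is increasing. Only the decreasing part of each line remains in doubt.

Theorem \ref{convex} does not decide whether $\partial H$ is $C^2$ at the poles. In view of \cite{HV}, we expect that $R(\tau-s)^2\sim2s\log\log(1/s)$ in every dimension.

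We have proved the fluctuation theorems only for Propp's walk in the plane. It is natural to expect the same orders for any genuinely two-dimensional walk with bounded steps and nonzero mean. With $d$ transverse dimensions, the heuristic of Section \ref{heuristic} gives the variance $\int_1^{N^2}s^{-d/2}ds$ for the odometer at the front. This is a power of $N$ for $d=1$, a logarithm for $d=2$, and bounded for $d\ge3$. The power law of Theorem \ref{clt} should thus be special to the plane, and in $\Z^3$ one may look for a logarithmically correlated field at the front.

Finally, at $s$ levels behind the front, a translation in time by $\sqrt N$ moves the sides by roughly $\sqrt{N/s}$. This suggests that, up to logarithmic factors, the passage from Theorem \ref{maxfluc} to Theorem \ref{clt} takes place about $T^{1/3}$ levels behind the front. It would be interesting to have one estimate that covers the whole boundary.

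\end{document}
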